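\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent\textbf{STEP #1} \emph{#2}\par}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Symmetry beyond the critical exponent]{Radial symmetry for the $p$-Laplace equation beyond the critical exponent: the threshold $p=N/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Positive solutions of $-\Delta_pu=u^q$ in $\R^N$, $1<p<N$, are known to be radial when $q=p^*-1$. We prove that for $p>N/2$ they remain radial, with no condition at infinity, on an interval of supercritical exponents that reaches past the Serrin exponent of dimension $N-1$. For $p<N/2$ we construct nonradial solutions for every $q>p^*-1$ close to $p^*-1$.
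\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the positive solutions of
\begin{equation}\label{LE}
-\Delta_pu=u^q\quad\text{in }\R^N,\qquad 1<p<N .
\end{equation}
The Serrin and Sobolev exponents of dimension $n>p$ are
\[
s_n=\frac{n(p-1)}{n-p},\qquad q_n=\frac{np}{n-p}-1 ,
\]
and we put $s_n=q_n=\infty$ if $n\le p$. Thus $q_N=p^*-1$.

\begin{remark}\label{reg}\rm
A solution is always a weak solution in $W^{1,p}_{loc}\cap L^\infty_{loc}$. If $w$ is in this class and $\Delta_pw$ is locally bounded, then $w\in C^{1,\alpha}_{loc}$, with estimates depending only on local bounds for $w$ and $\Delta_pw$ \cite{Di,To}.
\end{remark}

For $p-1<q<q_N$ there are no positive solutions \cite{SZ}. For $q=q_N$, Damascelli, Merch\'an, Montoro and Sciunzi \cite{DMMS} proved that the positive solutions in $\mathcal D^{1,p}(\R^N)$ are radial when $\frac{2N}{N+2}\le p<2$. V\'etois \cite{Ve} and Sciunzi \cite{Sc} covered the other values of $p$. The energy assumption was removed for some $p$ in \cite{CMR,Ou} and for all $p$ by Zhang \cite{Zh}; see also \cite{Le,HSW}. The restriction that remains is the value of $q$.

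Positive radial solutions exist for all $q\ge q_N$ \cite{NS}. Consequently, for $q\ge q_{N-1}$ there are nonradial solutions, independent of one variable. For $p=2$ and $q_N<q<q_{N-1}$, Zou \cite{Zo} proved radial symmetry under the assumption $u\le C|x|^{-2/(q-1)}$. It is natural to ask whether all positive solutions are radial for $q<q_{N-1}$, or at least for $q$ close to $q_N$. Our main result is the following.

\begin{theorem}\label{main}
Let $1<p<N$. There is $\eps=\eps(N,p)>0$ with these properties.
\begin{itemize}
\item[$(i)$] If $p>N/2$ and $q_N<q<s_{N-1}+\eps$, every positive solution of \eqref{LE} is radial and strictly decreasing about some point.
\item[$(ii)$] If $p<N/2$ and $q_N<q<q_N+\eps$, then \eqref{LE} has a bounded positive solution that is not radial about any point.
\item[$(iii)$] The conclusion of $(ii)$ also holds if $p<N-1$ and $q>q_{N-1}-\eps$.
\end{itemize}
\end{theorem}

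Note that $q_N<s_{N-1}$ exactly when $p>N/2$. So symmetry survives the critical exponent if $p>N/2$ and is lost immediately if $p<N/2$. Moreover, it holds for all $q<q_{N-1}$ if and only if $p\ge N-1$. For $N/2<p<N-1$, the interval of symmetry starting at $q_N$ ends strictly between $s_{N-1}$ and $q_{N-1}$.

The theorem does not settle every case. We do not know whether symmetry survives $q_N$ when $p=N/2$, the number $\eps$ is not explicit, and the exponents between the ranges above are not treated.

Both $(i)$ and $(ii)$ use the next criterion, which contains the symmetry theorems of \cite{DMMS,Ve,Sc} for \eqref{LE}.

\begin{theorem}\label{crit}
Let $N\ge2$, $p>1$, and let $f:[0,\infty)\times\R\to[0,\infty)$ be continuous and nonincreasing in the first variable. Let $u$ be a nonconstant solution of $-\Delta_pu=f(|x|,u)$ in $\R^N$, bounded below, such that
\begin{equation}\label{H}
\liminf_{r\to\infty}\int_{\partial B_r(z)}|\nabla u|^p=0\qquad\text{for every }z\in\R^N.
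\end{equation}
Then $u(x)=v(|x-x_0|)$ for some $x_0$. There is $r_0\ge0$ such that $v$ is constant on $[0,r_0]$ and $v'<0$ on $(r_0,\infty)$. If $f(|x|,u(x))>0$ everywhere, then $r_0=0$.
\end{theorem}

Condition \eqref{H} holds if $\int_{B_R}|\nabla u|^p=o(R)$. The solutions we construct for $(ii)$ have energy $O(R)$, so this rate is optimal. For $(i)$ we verify it through a universal estimate.

\begin{theorem}\label{energy}
Let $N/2<p\le N-1$. There is $\eps>0$ such that, for $q_N<q<s_{N-1}+\eps$, every positive solution of \eqref{LE} satisfies
\[
\int_{B_R(z)}\big(|\nabla u|^p+u^{q+1}\big)\le KR^{\sigma},\qquad \sigma=N-\frac{p(q+1)}{q+1-p}\in(0,1),
\]
for all $z$ and $R$, where $K=K(N,p,q)$.
\end{theorem}

Several ideas are borrowed. Theorem \ref{crit} goes through Brock's notion of local symmetry \cite{Br}. Its proof was suggested by his continuous Steiner symmetrization, in the bounded-speed form of \cite{CHVY}, although no rearrangement is used. Theorem \ref{energy} uses the Pohozaev identity on well chosen spheres as in \cite{So}, Hedberg's argument \cite{He}, and the doubling argument of \cite{PQS}. The nonradial solutions are periodic in one variable. For other equations, solutions of this kind were found by bifurcation in \cite{Da} and by gluing bubbles in \cite{LWX}; we use a topological shooting argument.

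Theorem \ref{crit} is proved in Section \ref{s2}, Theorems \ref{energy} and \ref{main}$(i)$ in Section \ref{s3}, and the rest of Theorem \ref{main} in Section \ref{s4}.

\section{Symmetry of solutions}\label{s2}

We write $a(\xi)=|\xi|^{p-2}\xi$ and $p'=p/(p-1)$. For a unit vector $e$ set
\[
Y_e[w]=\partial_ew\,a(\nabla w)-\tfrac1p|\nabla w|^pe .
\]

\begin{lemma}\label{quot}
Let $w$ be locally Lipschitz in an open set $D$, let $0\le\eta\in C^1_c(D)$, and let $\varphi_\tau=\eta\,(w(\cdot-\tau e)-w)/\tau$. Then
\begin{equation}\label{dq}
\limsup_{\tau\downarrow0}\int a(\nabla w)\cdot\nabla\varphi_\tau\le-\int Y_e[w]\cdot\nabla\eta .
\end{equation}
If $-\Delta_pw=h$ is continuous, then for all $\eta\in C^1_c(D)$
\begin{equation}\label{stress}
\int Y_e[w]\cdot\nabla\eta=\int\eta\,h\,\partial_ew .
\end{equation}
\end{lemma}

\begin{proof}
Since $a(\xi)\cdot(\xi'-\xi)\le\frac1p(|\xi'|^p-|\xi|^p)$, the integral on the left of \eqref{dq} is at most
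\[
\frac1p\int|\nabla w|^p\,\frac{\eta(\cdot+\tau e)-\eta}{\tau}+\int\frac{w(\cdot-\tau e)-w}{\tau}\,a(\nabla w)\cdot\nabla\eta .
\]
Dominated convergence gives \eqref{dq}. Applying it to $e$ and $-e$ gives \eqref{stress} for $\eta\ge0$, and hence for all $\eta$.
\end{proof}

The Pohozaev identities used later follow from \eqref{stress} by taking $e=e_i$, letting $\eta$ be $x_i$ times a cut-off function, and summing over $i$.

In the rest of this section $u$ is as in Theorem \ref{crit}. Any hyperplane can be written as $T=\{x\cdot e=\lambda\}$ with $\lambda\ge0$. We use coordinates $(t,y)$ defined by $x=(\lambda+t)e+y$, $y\perp e$, and put $H=\{t>0\}$, $Y=Y_e$ and $g(t,y,s)=f(|x|,s)$. Since $\lambda\ge0$,
\begin{equation}\label{gmon}
g(t',y,s)\ge g(t,y,s)\qquad\text{if }|t'|\le t .
\end{equation}
Define on $\overline H$
\[
m(t,y)=\min_{|t'|\le t}u(t',y).
\]
This function is locally Lipschitz and nonincreasing in $t$. Also $m\le u$, with equality on $T$.

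\begin{lemma}\label{minf}
If $m$ is differentiable at $(t,y)\in H$ and the minimum is attained at $t'$, then
\begin{equation}\label{gradm}
\nabla_ym(t,y)=\nabla_yu(t',y),\qquad \partial_tm(t,y)=-|\partial_tu(t',y)| ,
\end{equation}
and $|t'|=t$ unless $\partial_tm(t,y)=0$. Moreover, $\mu=-\Delta_pm-g(\cdot,m)$ is a nonnegative measure in $H$.
\end{lemma}

\begin{proof}
We have $m(t,y)=\min_{|\theta|\le1}u(\theta t,y)$. At a point of differentiability, $\nabla m$ is the gradient of any of these $C^1$ functions that attains the minimum. For such a $\theta$ we have $\theta\,\partial_tu(\theta t,y)\le0$, and $\partial_tu(\theta t,y)=0$ if $|\theta|<1$. This proves the first statement.

Fix $b>0$. In the slab $b/2<t<b$, $m$ is the minimum of the functions $u(\pm(t-\tau),y)$, $0\le\tau\le b$. By \eqref{gmon} each of them satisfies $-\Delta_pw\ge g(\cdot,w)$ there.

This inequality passes to the minimum of two locally Lipschitz functions $w_1,w_2$. Indeed, test the two inequalities with $\varphi\chi$ and $\varphi(1-\chi)$, where $\varphi\ge0$ and $\chi=\min\{1,(w_2-w_1)_+/\delta\}$. Add them, drop the term $\varphi\,(a(\nabla w_1)-a(\nabla w_2))\cdot\nabla\chi\le0$, and let $\delta\to0$.

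So the inequality holds for the minima $m_j$ over finite sets of parameters that become dense. Clearly $m_j\to m$ locally uniformly. At a point where $m$ and all $m_j$ are differentiable, any limit of minimizing parameters for $m_j$ is minimizing for $m$, so $\nabla m_j\to\nabla m$. Bounded convergence gives $\mu\ge0$.
\end{proof}

\begin{theorem}[Local symmetry]\label{local}
Let $x\ne x'$ and $\omega=(x'-x)/|x'-x|$. Suppose that $u(x)=u(x')<u$ on the open segment from $x$ to $x'$, and that $\partial_\omega u(x)>0$. Then
\[
\nabla u(x')=\nabla u(x)-2\,\partial_\omega u(x)\,\omega .
\]
\end{theorem}

\begin{proof}
\step{1}{For any $T$, $\mu$ vanishes on every open set $O\subset H$ in which $\partial_tm\le-\delta<0$ a.e.}
Let $Q\subset O$ be compact and $z\in T$. Let $\zeta=\psi(|x-z|)\in C^1_c(\R^N)$ with $\psi$ nonincreasing and $\zeta=1$ on $Q$. Put $\eta=\zeta\chi(t/\eps)$, where $\chi$ is smooth and increases from $0$ to $1$ on $[1,2]$, being constant elsewhere.

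For $w=m$, the function $\varphi_\tau$ of Lemma \ref{quot} is nonnegative, and it is at least $\delta$ on $Q$ when $\tau$ and $\eps$ are small. Using \eqref{dq} for $m$ and \eqref{stress} for $u$, we get
\begin{equation}\label{key}
\delta\mu(Q)\le\int_H(Y[u]-Y[m])\cdot\nabla\eta-\int_H\eta\,\big(g(\cdot,u)\partial_tu-g(\cdot,m)\partial_tm\big).
\end{equation}
By \eqref{gradm}, $Y[m](t,y)\cdot e=Y[u](t',y)\cdot e$ for some $|t'|\le t$. Since $\nabla u$ is continuous, the term containing $\chi'$ tends to zero with $\eps$. Thus \eqref{key} holds with $\zeta$ in place of $\eta$.

The last integral is then nonnegative. To see this, fix $y$ and let $k=\zeta g$, which is nonincreasing in $t\ge0$. If $k$ is $C^1$ in $t$, differentiate $\int_{m(t,y)}^{u(t,y)}k(t,y,s)\,ds$, which vanishes for $t=0$ and for large $t$. This gives
\[
\int_0^\infty\big(k(\cdot,u)\partial_tu-k(\cdot,m)\partial_tm\big)\,dt=-\int_0^\infty\!\!\int_m^u\partial_tk\,ds\,dt\ge0 .
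\]
In general, replace $k$ by its average over $[t,t+\tau]$ and let $\tau\to0$.

Where $\partial_tm=0$ we have $-Y[m]\cdot\nabla\zeta=\frac1p|\nabla m|^p\partial_t\zeta\le0$. At almost every other point, $|\nabla m(t,y)|=|\nabla u(\pm t,y)|$ for one choice of sign. Since $|Y[w]|\le2|\nabla w|^p$ and $\zeta$ is even in $t$,
\[
\delta\mu(Q)\le4\int_{\R^N}|\nabla\zeta||\nabla u|^p .
\]
Letting $\psi$ approximate the indicator of $[0,r]$, we obtain $\delta\mu(Q)\le4\int_{\partial B_r(z)}|\nabla u|^p$ for all large $r$. By \eqref{H}, $\mu(Q)=0$.

\step{2}{The conclusion holds if $\partial_\omega u(x')<0$.}
The roles of $x$ and $x'$ are now symmetric. Let $T$ bisect the segment, and assume $x'\in H$. Near $x'$ we have $m=\min\{u(t,y),u(-t,y)\}$, and both functions have negative $t$-derivative. By Step 1, $-\Delta_pm=g(\cdot,m)$ near $x'$, so $m$ is $C^1$ there by Remark \ref{reg}. Both functions lie above $m$ and touch it at $x'$. Hence their gradients agree at $x'$, which is the claim.

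\step{3}{The general case.}
By Sard's theorem in one variable, the restriction of $u$ to the segment has regular values $s_j\downarrow u(x)$. Let $x_j$ and $x_j'$ be the first two points of the segment where $u=s_j$. Then $x_j\to x$ and $x_j'\to x'$. Apply Step 2 to $x_j,x_j'$ and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
\step{1}{If $\nabla u(\bar x)\ne0$ and $s=u(\bar x)$, some component of $\{u>s\}$ is a ball $B$ with $\bar x\in\partial B$, and $\nabla u\ne0$ on $\partial B$.}
Let $\nu=\nabla u(\bar x)/|\nabla u(\bar x)|$. For $\omega$ in the open hemisphere $S^+=\{\omega\cdot\nu>0\}$, let $\ell(\omega)\in(0,\infty]$ be the first positive time at which $u(\bar x+t\omega)=s$.

Suppose that $\ell\equiv\infty$, so that $u>s$ in a half-space. In the annulus $\rho<|x-\bar x-\rho\nu|<2\rho$, $u$ lies above the radial $p$-harmonic function equal to $s$ on the inner sphere and to $\inf u$ on the outer one. Hence $|\nabla u(\bar x)|\le C(s-\inf u)/\rho$ for all $\rho$, which is absurd.

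Whenever $\ell(\omega)<\infty$, Theorem \ref{local} gives
\[
\nabla u(\bar x+\ell(\omega)\omega)=|\nabla u(\bar x)|\,\big(\nu-2(\nu\cdot\omega)\omega\big).
\]
The crossing is therefore transversal, and $\ell$ is finite and $C^1$ near $\omega$. Differentiating $u(\bar x+\ell(\omega)\omega)=s$ in a direction $\xi\perp\omega$ gives $(\nu\cdot\omega)\partial_\xi\ell=\ell\,\nu\cdot\xi$. So $\ell(\omega)/(\nu\cdot\omega)$ is locally constant on $\{\ell<\infty\}$.

Let $2\rho$ be one of its values. The set where $\ell(\omega)=2\rho\,\nu\cdot\omega$ is open. It is also closed in $S^+$: at a limit point $\omega$ we have $u(\bar x+2\rho(\nu\cdot\omega)\omega)=s$, so $\ell$ is finite and hence continuous there. Thus this set is $S^+$, and $B=B_\rho(\bar x+\rho\nu)$.

\step{2}{If $B=B_\rho(z)$ is such a ball, $u$ is radial about $z$ near $\partial B$.}
For $s'$ near $s$, the implicit function theorem gives a $C^1$ function $R(s',\omega)$, $|\omega|=1$, with $R(s,\omega)=\rho$ and $u(z+R(s',\omega)\omega)=s'$. The domain bounded by this radial graph is a component of $\{u>s'\}$, so it is a ball by Step 1. Theorem \ref{local}, applied to the chords through $z$, gives $\partial_{s'}R(s',\omega)=\partial_{s'}R(s',-\omega)$. Hence $R(s',\omega)=R(s',-\omega)$, and the ball is centered at $z$.

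\step{3}{Conclusion.}
Since $u$ is not constant, there is a ball $B_\rho(z)$ as above. Let $(r_0,r_1)\ni\rho$ be the largest interval such that $u=v(|x-z|)$, with $v'<0$, on the corresponding annulus. If $0<r_i<\infty$, then $v'(r_i)=0$. Otherwise the ball given by Step 1 at a point of $\partial B_{r_i}(z)$ would be $B_{r_i}(z)$, and Step 2 would enlarge the interval.

On $(r_0,r_1)$ we have
\[
|\partial B_r|\,|v'(r)|^{p-1}=\int_{B_r(z)}f(|x|,u),
\]
which is positive and nondecreasing in $r$. So $r_1=\infty$. If $r_0>0$, then $f(|x|,u)=0$ in $B_{r_0}(z)$. In that ball $u$ is $p$-harmonic with constant boundary values, hence constant.
\end{proof}

\section{Proof of Theorem \ref{energy} and Theorem \ref{main}$(i)$}\label{s3}

We recall three potential estimates. For $h\ge0$ let
\[
\mathbf Wh(x)=\int_0^\infty\Big(\rho^{p-N}\int_{B_\rho(x)}h\Big)^{\frac1{p-1}}\frac{d\rho}\rho,\qquad
\mathbf Ih(x)=\int_0^1\rho^{-N}\int_{B_\rho(x)}h\;d\rho .
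\]

\begin{theorem}\label{pot}
Let $1<p<N$ and $0\le h\in L^\infty_{loc}(\R^N)$. The constants below depend only on $N$ and $p$.
\begin{itemize}
\item[$(a)$] If $u\ge0$ and $-\Delta_pu=h$ in $\R^N$, then $u\ge c\,\mathbf Wh$ \cite{KM}.
\item[$(b)$] If $B$ is a ball, $u\in W^{1,p}_0(B)$ and $-\Delta_pu=h$ in $B$, then $u\le C\,\mathbf Wh$ \cite{PV}.
\item[$(c)$] If $p>3/2$ and $-\Delta_pu=h$ in $\R^N$, then
\[
|\nabla u(x)|\le C\,\mathbf Ih(x)^{1/(p-1)}+C\int_{B_1(x)}|\nabla u| .
\]
\end{itemize}
\end{theorem}

Part $(c)$ is in \cite{KuMi} for $p\ge2$. For $p<2$ it follows from \cite[Theorem 1.1]{DZ} and Jensen's inequality.

Let $u$ be a positive solution of \eqref{LE} with $q>q_N$. Put $\beta=p/(q+1-p)$ and $\mathcal E=|\nabla u|^p+u^{q+1}$. The functions $r^\beta u(z+rx)$ are again solutions, and
\[
\Theta(z,r)=r^{-\sigma}\int_{B_r(z)}\mathcal E
\]
is invariant under this scaling. Theorem \ref{pot}$(a)$ gives the first inequality in
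\begin{equation}\label{mass}
\inf_{B_r(z)}u\ge c\Big(r^{p-N}\int_{B_r(z)}u^q\Big)^{\frac1{p-1}},\qquad \int_{B_r(z)}u^q\le Cr^{N-\beta q},
\end{equation}
and the second follows from the first because $q>p-1$. Testing \eqref{LE} with $\eta^pu^{1-p}$, where $\eta$ is a cut-off function, gives
\begin{equation}\label{log}
\int_{B_r(z)}|\nabla\log u|^p\le Cr^{N-p}.
\end{equation}
We also have the identities
\begin{align*}
\int_{B_r}\Big(\frac{N-p}p|\nabla u|^p-\frac{N u^{q+1}}{q+1}\Big)&=r\int_{\partial B_r}\Big(\frac{|\nabla u|^p}p-|\nabla u|^{p-2}(\partial_ru)^2-\frac{u^{q+1}}{q+1}\Big),\\
\int_{B_r}\big(|\nabla u|^p-u^{q+1}\big)&=\int_{\partial B_r}u|\nabla u|^{p-2}\partial_ru .
\end{align*}
Subtract $\frac{N-p}p+\frac N{q+1}$ times the second from twice the first. The left side becomes $(\frac{N-p}p-\frac N{q+1})\int_{B_r}\mathcal E$, and the coefficient is positive. On the right, use $u|\nabla u|^{p-1}\le u^p+|\nabla u|^p$ and absorb $u^p$ in the negative term. This gives
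\begin{equation}\label{poh}
\int_{B_r}\mathcal E\le C\int_{\partial B_r}|\nabla u|^p+C,\qquad 1\le r\le3 .
\end{equation}
These constants, and those of the next lemma, are uniform for $q$ near $s_{N-1}$ when $N/2<p<N-1$.

\begin{lemma}\label{light}
Let $N/2<p\le N-1$, and let $q>q_N$ be either smaller than $s_{N-1}$ or sufficiently close to it. Put $\delta=\int_{B_4}u^q$ and $E=\int_{B_4}\mathcal E$. Then
\begin{equation}\label{feed}
\int_{B_1}\mathcal E\le C\delta^{1/N}E^{b}+CE^{p/(q+1)}+C .
\end{equation}
Here $b=b(N,p,q)<1$ if $q<s_{N-1}$, while $b\ge1$ and $b\to1$ as $q\downarrow s_{N-1}$.
\end{lemma}

\begin{proof}
The assumptions imply $N\ge3$ and $p>3/2$. Let $M$ be the Hardy--Littlewood maximal function of $u^q\mathbf 1_{B_3}$, so that $\int M^{(q+1)/q}\le CE$. By Chebyshev's inequality and the weak type estimate for the maximal function in one variable, there is $r\in(1,2)$ such that, for all $\rho\le1$,
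\[
\int_{\partial B_r}M^{\frac{q+1}q}\le CE,\qquad\int_{||x|-r|<\rho}u^q\le C\delta\rho,\qquad\int_{||x|-r|<\rho}u^{q+1}\le CE\rho .
\]
For $x\in\partial B_r$ and $\vartheta\in[0,1]$, H\"older's inequality gives
\[
\rho^{-N}\int_{B_\rho(x)}u^q\le C\min\big\{M(x),\ \delta\rho^{1-N},\ (E\rho^{1-N})^{\frac q{q+1}}\big\}\le C\min\{M(x),\Lambda\rho^{-\kappa}\},
\]
where $\Lambda=\delta^{1-\vartheta}E^{\vartheta q/(q+1)}$ and $\kappa=(N-1)(1-\frac\vartheta{q+1})$. If $\kappa>1$, integration in $\rho$ yields $\mathbf I(u^q)\le C\Lambda^{1/\kappa}M^{1-1/\kappa}$ on $\partial B_r$. If also $p'(1-1/\kappa)\le(q+1)/q$, we obtain
\[
\int_{\partial B_r}\mathbf I(u^q)^{p'}\le C\delta^{p'(1-\vartheta)/\kappa}E^b,\qquad b=\frac{p'q}{q+1}\Big(1-\frac{1-\vartheta}\kappa\Big).
\]
For $\vartheta=0$ the last condition reads $q\le s_{N-1}$, and $b\le1$ with equality only at $q=s_{N-1}$. For $q$ slightly larger, choose $\vartheta$ so that the condition is an equality. Then $b>1$, and $\vartheta\to0$, $b\to1$ as $q\downarrow s_{N-1}$. In both cases the exponent of $\delta$ exceeds $1/N$, and $\delta\le C$ by \eqref{mass}.

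Finally $p'<3<q+1$, so \eqref{log} gives
\[
\int_{B_3}|\nabla u|\le C\|u\|_{L^{p'}(B_3)}\le CE^{1/(q+1)} .
\]
Theorem \ref{pot}$(c)$ and \eqref{poh} now give \eqref{feed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
We have $0<\sigma<1$ for $q_N<q<q_{N-1}$. Suppose that $\Theta>K$ somewhere, with $K>1$ to be chosen.

\step{1}{After rescaling, $\Theta(0,1)=K$ and $\Theta(z,r)\le K$ for $|z|\le10$, $r\le1/2$.}
The function $\ell(z)=\inf\{r:\Theta(z,r)>K\}$ is finite somewhere. It is locally bounded away from zero, since $\mathcal E$ is continuous. So there is $z_0$ with $\ell(z_0)<\infty$ and $\ell\ge\ell(z_0)/2$ on $\overline{B_{10\ell(z_0)}(z_0)}$; otherwise we could construct a Cauchy sequence along which $\ell\to0$. Rescale so that $z_0=0$ and $\ell(0)=1$.

In particular $\int_{B_4}\mathcal E\le CK$. If $q<s_{N-1}$, then \eqref{feed} gives $K\le CK^b+CK^{p/(q+1)}+C$, which is false for large $K$. It remains to treat $p<N-1$ and $s_{N-1}\le q<s_{N-1}+\eps$. We choose a small $\theta>0$, then $K$, and then $\eps$.

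Call $z$ \emph{light at scale} $\rho$ if $\int_{B_{4\rho}(z)}u^q\le\delta_\theta\rho^{N-\beta q}$, and \emph{heavy} otherwise. We require $(4K)^{b-1}\le2$, which holds for small $\eps$. For a suitable $\delta_\theta>0$, rescaling \eqref{feed} and using Young's inequality gives
\begin{equation}\label{lightball}
\int_{B_\rho(z)}\mathcal E\le\theta\int_{B_{4\rho}(z)}\mathcal E+C_\theta\rho^\sigma
\end{equation}
whenever $|z|\le2$, $\rho\le1/8$ and $z$ is light at scale $\rho$. Constants with subscript $\theta$ do not depend on $K$ or $\eps$.

\step{2}{For small $\eps$ there is $\rho\in[\rho_\theta,1/8]$ for which the set $\mathcal R$ of radii $r\in(1,2)$ such that $\partial B_r$ contains a heavy point has measure at most $1/2$.}
Let $z$ be heavy at scale $\rho$. By \eqref{mass}, $\rho^\beta u\ge c_\theta$ on $B_\rho(z)$, and $\rho^\beta u\le C_1$ on at least half of this ball. With $D_\rho=\{c_\theta\le\rho^\beta u\le C_1\}$ we therefore have
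\[
\int_{B_\rho(z)\cap D_\rho}u^q\ge c_\theta'\rho^{N-\beta q}.
\]
Take $\Gamma_\theta\ge8$ so large that the sets $D_\rho$ with $\rho=\Gamma_\theta^{-j}$, $j=1,\dots,J$, are disjoint. By \eqref{mass}, one of these scales satisfies $\int_{B_3\cap D_\rho}u^q\le C/J$.

For this scale, a maximal $2\rho$-separated subset of $\mathcal R$ gives disjoint balls $B_\rho(z)$ with heavy centers. Counting them, we get
\[
|\mathcal R|\le\frac{C}{c'_\theta J}\,\rho^{\beta q+1-N}.
\]
Fix $J$ with $C/(c_\theta'J)\le1/4$ and put $\rho_\theta=\Gamma_\theta^{-J}$. Since $\beta q=N-1$ when $q=s_{N-1}$, the last factor is at most $2$ for small $\eps$.

\step{3}{Conclusion.}
By Fubini's theorem and Chebyshev's inequality, there is $r\in(1,2)\setminus\mathcal R$ with $\int_{||x|-r|<4\rho}\mathcal E\le C\rho K$. Cover the shell $r<|x|<r+\rho/2$ by at most $C\rho^{1-N}$ balls $B_\rho(z)$, $z\in\partial B_r$, such that the balls $B_{4\rho}(z)$ have bounded overlap. Summing \eqref{lightball}, we find $r'\in(r,r+\rho/2)$ with $\int_{\partial B_{r'}}\mathcal E\le C\theta K+C'_\theta$. By \eqref{poh},
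\[
K=\int_{B_1}\mathcal E\le C\theta K+C''_\theta .
\]
This is false if $C\theta\le1/2$ and $K>2C''_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
By Theorem \ref{crit} it is enough to check \eqref{H}. If $p\le N-1$, this follows from Theorem \ref{energy}, since $\sigma<1$.

Let $p>N-1$. By \eqref{log} there are arbitrarily large $r$ with $\int_{\partial B_r(z)}|\nabla\log u|^p\le Cr^{N-1-p}$. Morrey's inequality on the sphere and the minimum principle give
\[
\max_{\partial B_r(z)}u\le C\min_{\partial B_r(z)}u\le Cu(z).
\]
Hence $\int_{\partial B_r(z)}|\nabla u|^p\le Cu(z)^pr^{N-1-p}\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}$(ii)$ and $(iii)$}\label{s4}

Here $p<N-1$ and $x=(y,t)\in\R^{N-1}\times\R$. For $n>p$ let $\alpha_n=\frac{n-p}{p-1}$ and
\[
U_n(r)=\Big(1+\frac{p-1}{n-p}\,n^{-\frac1{p-1}}r^{p'}\Big)^{-\frac{n-p}p} ,
\]
which solves the critical equation in $\R^n$. We write $V(y,t)=U_{N-1}(|y|)$.

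\begin{lemma}\label{ode}
Let $q>s_n$ and let $W$ be continuous and radial, with $U_n<W\le CU_n$. Let $u$ be a radial solution of $-\Delta_pu=\min\{u_+,W\}^q$ in $\R^n$ with $u(0)=1$.
\begin{itemize}
\item[$(a)$] If $q=q_n$, then $u=U_n$.
\item[$(b)$] If $q<q_n$, then $\lim_{r\to\infty}u(r)<0$.
\item[$(c)$] If $u\le W$, then $q\le q_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $u'<0$ for $r>0$. Put $\kappa=\frac1{q+1}-\frac1{q_n+1}$. On an interval starting at $0$ on which $0<u\le W$, the Pohozaev identity reads
\[
P(r):=\frac{r^n|u'|^p}{p'}-\frac{n-p}pr^{n-1}u|u'|^{p-1}+\frac{r^nu^{q+1}}{q+1}=n\kappa\int_0^r\rho^{n-1}u^{q+1}d\rho .
\]
The function $Q=r^{-1}|u'|^{p-1}u^{-n(p-1)/(n-p)}$ satisfies $Q(0^+)=1/n$ and
\[
\frac{r^nu|u'|^{p-1}}{q_n+1}\,\frac{Q'}Q=P-\kappa r^nu^{q+1}=n\kappa\int_0^r\rho^{n-1}\big(u(\rho)^{q+1}-u(r)^{q+1}\big)d\rho .
\]
If $q\le q_n$, then $Q\ge1/n$. This integrates to $u\le U_n<W$, with $u=U_n$ if $q=q_n$. By continuity these conclusions hold as long as $u>0$. This proves $(a)$, and shows that $u\le W$ in case $(b)$.

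Now let $u\le W$. If $u$ vanishes at some $R$, then $P(R)>0$, so $q<q_n$, and the limit of $u$ is negative. Otherwise $0<u\le Cr^{-\alpha_n}$ and, since $\alpha_nq>n$, also $|u'|\le Cr^{-\alpha_n-1}$. Then $P(\infty)=0$, so $q=q_n$. This proves $(b)$ and $(c)$.
\end{proof}

For $L\in[0,\infty]$ let $d_L(t)=\operatorname{dist}(t,L\mathbb Z)$, with $d_0=0$ and $d_\infty=|t|$. Let $\Omega_L=\{|t|<L/2\}$. Denote by $\mathcal C_L$ the set of continuous functions of $(|y|,d_L(t))$ that are nonincreasing in both variables. For $L\ge1$ set
\[
w_L=(1+d)^{-\alpha_N}(1+d/L)^{\frac1{p-1}},\qquad d=\big(|y|^2+d_L(t)^2\big)^{1/2}.
\]
Then $w_L\in\mathcal C_L$ and $w_L\le(1+d)^{-\alpha_{N-1}}$. Moreover $w_\infty$ is comparable to $U_N$, and $w_1$ to $V$. We treat two cases together:
\begin{itemize}
\item[(I)] $p<N/2$, $n=N$, $w=w_L$, $1\le L\le\infty$;
\item[(II)] $n=N-1$, $w=V$, $0\le L<\infty$.
\end{itemize}
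In both cases we can fix $\underline q$ with $s_{N-1}<\underline q<q_n$. In case (I) this is exactly the assumption $p<N/2$.

\begin{lemma}\label{green}
There is $C_0$, independent of $L$, such that for $h\in\mathcal C_L$ with $0\le h\le Mw^{\underline q}$ the problem
\[
-\Delta_pv=h,\qquad v\in\mathcal C_L,\qquad 0\le v\le C_0M^{1/(p-1)}w
\]
has a unique solution $v=\mathcal Gh$. It satisfies $\int_{\Omega_L}|\nabla v|^p=\int_{\Omega_L}hv<\infty$.
\end{lemma}

\begin{proof}
We first show that $\mathbf W(w_L^{\underline q})\le Cw_L$; the choice $L=1$ then covers case (II). Since $\alpha_{N-1}\underline q>N-1$ and $\alpha_N\underline q>N$,
\[
\int_{\Omega_L}w_L^{\underline q}\le C+CL^{N-\alpha_N\underline q}\le C .
\]
So the integral of $w_L^{\underline q}$ over any ball of radius $\rho$ is at most $C(1+\rho/L)$. The radii $\rho\ge(1+d)/2$ therefore contribute at most $Cw_L(x)$ to the potential at $x$. On smaller balls $w_L\le Cw_L(x)$, so the other radii contribute at most $C(w_L^{\underline q}(1+d)^p)^{1/(p-1)}$. This is at most $Cw_L$, because $\alpha_{N-1}(\underline q+1-p)>p$.

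By Theorem \ref{pot}$(b)$, the solutions with zero boundary values in $B_j$ increase to a solution $v$ with the stated bound. It is the least nonnegative solution, so it has all the symmetries of $h$.

Testing with $(v_1-v_2-\tau)_+$ gives the comparison principle for decaying functions on the cylinder $\R^{N-1}\times\R/L\mathbb Z$, which is read as $\R^{N-1}$ if $L=0$ and as $\R^N$ if $L=\infty$. This proves uniqueness. Comparing $v$ with its reflections in $\{y_1>\lambda\}$, $\lambda>0$, and in $\{\lambda<t<\lambda+L/2\}$, $0<\lambda<L/2$, gives $v\in\mathcal C_L$. Testing with $(v-\tau)_+$ and letting $\tau\to0$ gives the last identity.
\end{proof}

We now set up the shooting argument. Fix $A>1$ and let $q\in[\underline q,q_n+1]$. Let $k=1$ in case (I). In case (II) let $k(t)=1+\kappa L\cos(2\pi t/L)$, where $\kappa\ge0$ and $\kappa L\le1/2$, with $k=1$ if $L=0$. A \emph{shot} is a function $u\in\mathcal C_L$ such that
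\begin{equation}\label{shot}
u=v+\gamma,\qquad v=\mathcal G\big(k\min\{u_+,Aw\}^q\big),\qquad\gamma=1-v(0).
\end{equation}
Thus $u\le u(0)=1$, and $\gamma$ is the limit of $u$ as $|y|\to\infty$.

Shots are fixed points of a compact map. Let $\mathcal K$ be the set of $\Lambda$-Lipschitz functions $u\in\mathcal C_\infty$ with $u(0)=1$. It is convex, and compact for the norm $\sup|u|/(1+|x|^2)$. For $u\in\mathcal K$ define $v$ and $\gamma$ by the last two formulas in \eqref{shot}, with $u$ evaluated at $(y,d_L(t))$, and put
\[
\Phi(u)(y,t)=v(y,\min\{|t|,L/2\})+\gamma .
\]
By Remark \ref{reg} and Lemma \ref{green}, $\Phi$ maps $\mathcal K$ into itself for a suitable $\Lambda$. By compactness and uniqueness, it is continuous in $u$ and in the parameters, including $L=0$ and $L=\infty$. Its fixed points, extended periodically from $\overline{\Omega_L}$, are the shots. Over a compact set of parameters the shots form a compact set in $C^1_{loc}$, on which $\gamma$ is continuous.

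Browder's theorem \cite{Bw} states that, for a continuous map $[0,1]\times\mathcal K\to\mathcal K$, the set of fixed points has a connected subset meeting both $\{0\}\times\mathcal K$ and $\{1\}\times\mathcal K$. Hence:

\smallskip
\noindent(B) \emph{If all shots have $\gamma<0$ at one end of a path of parameters and $\gamma>0$ at the other, then some shot over the path has $\gamma=0$.}
\smallskip

If $\gamma=0$, $k=1$ and $v<Aw$, then $u$ is a positive solution of \eqref{LE}. For $L<\infty$ it is periodic in $t$ and tends to zero as $|y|\to\infty$, so it is not radial about any point. Its energy in $B_R$ is $O(R)$ for large $R$.

\begin{lemma}\label{inactive}
For every sufficiently large $A$ the following holds. Let $u_j$ be shots with $q\to q_n$. Assume that $L\to\infty$ and $u_j\to U_N$ in case (I), or that $L$ is bounded, $\kappa\to0$ and $u_j\to V$ in case (II), the convergence being locally uniform. Then $v_j<Aw$ for large $j$.
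\end{lemma}

\begin{proof}
Fix $C_1\ge1$ with $U_N\le C_1w_\infty$, and take $A>C_1$. Let $h_j=-\Delta_pu_j$. For large $j$, outside a fixed ball in $\Omega_L$,
\[
h_j\le2A^{q_n+1}w^{q-\underline q}w^{\underline q}\le w^{\underline q}.
\]
Inside that ball, the convergence gives $h_j\le2C_1^{q_n}w^{\underline q}$ for large $j$. So $v_j\le C_0(2C_1^{q_n})^{1/(p-1)}w$, and this constant does not depend on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(ii)$]
We use case (I), with $A$ as in Lemma \ref{inactive}.

\step{1}{The sign of $\gamma$ for $L=\infty$.}
A shot with $L=\infty$ is bounded and has finite energy. Theorem \ref{crit} applies with $f(r,s)=\min\{s_+,A(1+r)^{-\alpha_N}\}^q$. So the shot is radial, and its center is the origin because it is even. By Lemma \ref{ode}$(a)$, the only shot at $(q,L)=(q_N,\infty)$ is $U_N$.

By compactness and Lemma \ref{inactive}, there are $\delta>0$ and $L_0<\infty$ such that $v<Aw$ whenever $|q-q_N|\le\delta$ and $L\ge L_0$. We stay in this range, where $\gamma\le0$ implies $u<Aw$. Lemma \ref{ode} shows that, for $L=\infty$, we have $\gamma>0$ if $q>q_N$ and $\gamma<0$ if $q<q_N$. By compactness we may enlarge $L_0$ so that $\gamma<0$ for all shots at $(q_N-\delta,L_0)$.

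\step{2}{If $\gamma=0$ and $L<\infty$, then $q>q_N$.}
In this case $u$ solves \eqref{LE}, and $E=\int_{\Omega_L}|\nabla u|^p=\int_{\Omega_L}u^{q+1}<\infty$. Let $u_0=u(\cdot,L/2)=\min_tu(\cdot,t)$. Since $\partial_tu=0$ on $\partial\Omega_L$, the Pohozaev identity in $\Omega_L$ gives
\[
\Big(\frac{N-p}p-\frac N{q+1}\Big)E=L\int_{\R^{N-1}}\Big(\frac{|\nabla u_0|^p}p-\frac{u_0^{q+1}}{q+1}\Big).
\]
For $T=\{t=0\}$, the function $m$ of Lemma \ref{minf} equals $u_0$ when $t\ge L/2$. The proof of that lemma does not use \eqref{H}, so $-\Delta_pu_0\ge u_0^q$ in $\R^{N-1}$. Testing with $(u_0-\tau)_+$ and letting $\tau\to0$ gives $\int|\nabla u_0|^p\ge\int u_0^{q+1}$. As $q+1>p$, the right side above is positive, so $q>q_N$.

\step{3}{Conclusion.}
By Step 2 and compactness, there is $\eps\in(0,\delta)$ such that no shot with $L=L_0$ and $q_N-\delta\le q\le q_N+\eps$ has $\gamma=0$. Given $q\in(q_N,q_N+\eps)$, apply (B) to the path
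\[
(q_N-\delta,L_0)\longrightarrow(q,L_0)\longrightarrow(q,\infty).
\]
The zero of $\gamma$ must lie on the second segment, at a finite $L$. This shot is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(iii)$]
For $q\ge q_{N-1}$, take a positive radial solution in $\R^{N-1}$ \cite{NS}. For $q<q_{N-1}$ we use case (II), with $n=N-1$ and $W=AV$. Since $y\cdot\nabla V/V\to-\alpha_n$ as $|y|\to\infty$, we can take $A$ as in Lemma \ref{inactive} and so large that
\begin{equation}\label{sign}
\frac{n-p}p+\frac{y\cdot\nabla V}V<0\qquad\text{wherever }W\le1 .
\end{equation}

\step{1}{If $q=q_n$ and $\kappa=0$, the only shot with $\gamma\le0$ is $V$.}
Let $L>0$, $h=\min\{u_+,W\}^q$ and $F(y,s)=\int_0^s\min\{\tau_+,W(y)\}^qd\tau$. The Pohozaev identity in the variables $y$ is
\[
\int_{\Omega_L}\Big(|\nabla u|^{p-2}(\partial_tu)^2+\frac{n-p}p|\nabla u|^p\Big)=\int_{\Omega_L}(nF+y\cdot\nabla_yF)(y,u).
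\]
All terms are integrable because $u\le v\le CV$. Inserting $\int|\nabla u|^p=\int h(u-\gamma)$ and $\frac{n-p}p=\frac n{q+1}$, we obtain
\[
\int_{\Omega_L}\Big(|\nabla u|^{p-2}(\partial_tu)^2-\gamma\,\frac{n-p}p\,h\Big)=q\int_{\Omega_L}(u-W)_+W^q\Big(\frac{n-p}p+\frac{y\cdot\nabla V}V\Big).
\]
The right side is nonpositive by \eqref{sign}, since $u\le1$. Hence $\partial_tu=0$, which is also true if $L=0$. Lemma \ref{ode}$(a)$ gives $u=V$.

\step{2}{There are $L_1>0$ and $\Psi\in C^1_c(\{y\ne0,\ 0<t<L_1/2\})$ such that}
\begin{equation}\label{unst}
\int Da(\nabla V)\nabla\Psi\cdot\nabla\Psi<q_n\int V^{q_n-1}\Psi^2 .
\end{equation}
For radial functions on $\R^n$ let
\[
\mathcal Q(\phi)=\int_{\R^n}\big((p-1)|U_n'|^{p-2}\phi'^2-q_nU_n^{q_n-1}\phi^2\big).
\]
By scale invariance, $Z=\frac{n-p}pU_n+rU_n'$ solves the associated linear equation for $r>0$. It has exactly one zero $r_*$, which is simple, and $|Z|+r|Z'|\le Cr^{-\alpha_n}$ at infinity. Let $Z_1=Z\mathbf 1_{\{r>r_*\}}$. Integration by parts gives $\mathcal Q(Z_1)=0$. It also shows that the first variation of $\mathcal Q$ at $Z_1$ is nonzero in the direction of any test function with $\psi(r_*)\ne0$.

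Perturbing $Z_1$, cutting off at infinity and smoothing, we find $\phi\in C^1_c(0,\infty)$ with $\mathcal Q(\phi)<0$. For large $L_1$, the function $\phi(|y|)\sin(2\pi t/L_1)$ satisfies \eqref{unst} on $0<t<L_1/2$. By density we may give it compact support.

\step{3}{There is $\eps>0$ such that, for $|q-q_n|<\eps$ and $0\le\kappa<\eps$, all shots with $L\le L_1$ and $\gamma\le0$ satisfy $v<W$. There are no such shots with $L=L_1$ and $\kappa>0$.}
By Step 1 and compactness, shots with $L\le L_1$ and $\gamma\le0$ converge to $V$ in $C^1_{loc}$ as $(q,\kappa)\to(q_n,0)$. So the first assertion follows from Lemma \ref{inactive}.

Let $u$ be such a shot with $L=L_1$ and $\kappa>0$. For small $\eps$, near the support of $\Psi$ we have $0<u<W$ and $\nabla u\ne0$, so $u$ is smooth there. The function $z=-\partial_tu\ge0$ satisfies
\[
-\operatorname{div}(Da(\nabla u)\nabla z)=kqu^{q-1}z-k'u^q>kqu^{q-1}z .
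\]
Hence $z>0$. Testing with $\Psi^2/z$ gives $\int kqu^{q-1}\Psi^2\le\int Da(\nabla u)\nabla\Psi\cdot\nabla\Psi$. For small $\eps$ this contradicts \eqref{unst}.

\step{4}{Conclusion.}
Fix $q\in(q_n-\eps,q_n)$ and $\kappa\in(0,\eps)$. All shots have $\gamma<0$ at $L=0$ by Lemma \ref{ode}$(b)$, and $\gamma>0$ at $L=L_1$ by Step 3. By (B) there is a shot with $\gamma=0$ and $L\le L_1$. Letting $\kappa\to0$, we obtain such a shot with $k=1$. It satisfies $v<W$ by Step 3, so it is a nonradial positive solution of \eqref{LE}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).
\bibitem{Bw} F. E. Browder, \emph{On continuity of fixed points under deformations of continuous mappings}, Summa Brasil. Math. 4 (1960).
\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019).
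\bibitem{CMR} G. Catino, D. D. Monticelli, A. Roncoroni, \emph{On the critical $p$-Laplace equation}, Adv. Math. 433 (2023).
\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro, B. Sciunzi, \emph{Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$}, Adv. Math. 265 (2014).
\bibitem{Da} E. N. Dancer, \emph{New solutions of equations on $\R^n$}, Ann. Scuola Norm. Sup. Pisa 30 (2001).
\bibitem{Di} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983).
\bibitem{DZ} H. Dong, H. Zhu, \emph{Gradient estimates for singular $p$-Laplace type equations with measure data}, J. Eur. Math. Soc. 26 (2024); arXiv:2102.08584.
\bibitem{HSW} J. He, L. Sun, Y. Wang, \emph{Rigidity for the critical $p$-Laplace equation on Riemannian manifolds}, arXiv:2612.13249.
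\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{KM} T. Kilpel\"ainen, J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994).
\bibitem{KuMi} T. Kuusi, G. Mingione, \emph{Linear potentials in nonlinear potential theory}, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{Le} P. Le, \emph{Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality}, arXiv:2610.00337.
\bibitem{LWX} Y. Y. Li, J. Wei, H. Xu, \emph{Multi-bump solutions of $-\Delta u=K(x)u^{(n+2)/(n-2)}$ on lattices in $\R^n$}, J. Reine Angew. Math. 743 (2018).
\bibitem{NS} W.-M. Ni, J. Serrin, \emph{Existence and non-existence theorems for ground states of quasilinear partial differential equations. The anomalous case}, Atti Convegni Lincei 77 (1986).
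\bibitem{Ou} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, arXiv:2210.05141.
\bibitem{PV} N. C. Phuc, I. E. Verbitsky, \emph{Quasilinear and Hessian equations of Lane--Emden type}, Ann. of Math. 168 (2008).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).
\bibitem{Sc} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}, Adv. Math. 291 (2016).
\bibitem{SZ} J. Serrin, H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. 189 (2002).
\bibitem{So} P. Souplet, \emph{The proof of the Lane--Emden conjecture in four space dimensions}, Adv. Math. 221 (2009).
\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).
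\bibitem{Ve} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}, J. Differential Equations 260 (2016).
\bibitem{Zh} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.
\bibitem{Zo} H. Zou, \emph{Symmetry of positive solutions of $\Delta u+u^p=0$ in $\R^n$}, J. Differential Equations 120 (1995).
\end{thebibliography}

\end{document}
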